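\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{examples}[lemma]{Examples}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mob}{\operatorname{mob}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}

\begin{document}

\title{Embedding problems and subgroups for affine curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

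\begin{abstract}
Let $\Pi$ be the \'etale fundamental group of an affine curve over an algebraically closed field of characteristic $p>0$. We determine exactly which finite embedding problems for $\Pi$ are properly solvable. The answer comes from a non-abelian Grothendieck--Ogus--Shafarevich formula. From it we deduce the diamond theorem for $\Pi$, with necessary and sufficient conditions. For hyperbolic curves over countable fields we also classify the normal subgroups of infinite index.
\end{abstract}
\maketitle

\section{Introduction}
In characteristic $0$ the \'etale fundamental group of an affine curve is a free profinite group. In characteristic $p>0$ it is neither free nor finitely generated. Its finite quotients are listed by Abhyankar's conjecture, a theorem of Raynaud \cite{Ray94} and Harbater \cite{Har94}. The list does not say how the quotients fit together, and this is what one needs in order to study subgroups. So one asks which finite embedding problems are solvable.

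Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $C$ is the complement of $r\geq 1$ points in a smooth connected projective $k$-curve of genus $g$. We put
\[
\Pi=\pi_1(C),\qquad d=2g+r-1 .
\]
Subgroups are closed and homomorphisms are continuous. A \textbf{finite embedding problem} is a pair of epimorphisms $(\mu\colon\Pi\to G,\ \alpha\colon\Gamma\to G)$ with $\Gamma$ finite. Its kernel is $A=\ker\alpha$. A \textbf{weak solution} is a homomorphism $\psi\colon\Pi\to\Gamma$ with $\alpha\psi=\mu$, and a \textbf{proper solution} is a surjective one. We write $p(A)$ for the subgroup generated by the Sylow $p$-subgroups of $A$.

Pop \cite{Pop95} and Harbater \cite{Har03} proved that a proper solution exists whenever $A=p(A)$. This reduces the question to kernels of order prime to $p$. For these, Grothendieck's specialization theorem gives the answer when $\mu$ is tamely ramified, and the Grothendieck--Ogus--Shafarevich formula gives it when $A$ is abelian. For wild $\mu$ and arbitrary $A$, the general results we know of produce solutions only after passing to a suitable open subgroup \cite{HS,BSK}. Our main theorem gives the answer in all cases.

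Let $V\to C$ be the $G$-cover defined by $\mu$. For a point at infinity $y$ of $V$, let $G_{y,0}\geq G_{y,1}\geq\cdots$ be the ramification groups in the lower numbering. Assume that $p\nmid|A|$, and let $B\leq\Gamma$ map onto $G$. By the Schur--Zassenhaus theorem, a $p$-subgroup $Q\leq G$ has an isomorphic lift $\tilde Q\leq B$, unique up to conjugation by $A\cap B$. So the numbers
\[
c_B(Q)=[A\cap B:C_{A\cap B}(\tilde Q)],\qquad
w(B)=|A\cap B|^{d}\prod_{y}\prod_{i\geq1}c_B(G_{y,i})^{|G_{y,i}|/|G|}
\]
are well defined. Let $\mob$ be the M\"obius function of the subgroup lattice.

\begin{theorem}\label{thm:main}
Let $(\mu\colon\Pi\to G,\ \alpha\colon\Gamma\to G)$ be a finite embedding problem with kernel $A$.
\begin{enumerate}
\item[(a)] If $p\nmid|A|$, then the number of weak solutions is $w(\Gamma)$, and the number of proper solutions is
\begin{equation}\label{eq:sum}
\sum_{B\leq\Gamma,\ \alpha(B)=G}\mob(B,\Gamma)\,w(B).
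\end{equation}
\item[(b)] In general, a proper solution exists if and only if the sum \eqref{eq:sum}, formed for $\Gamma/p(A)\to G$, is nonzero.
\end{enumerate}
\end{theorem}

The cover $V\to C$ need not lift to characteristic $0$. The point of the proof is that the formula for $w$ is compatible with extensions and with induction, which reduces it to a simple group $A$. By the classification of finite simple groups, the cover cut out by the action on such an $A$ has cyclic inertia groups. That cover does lift, by the Oort conjecture, now a theorem of Obus, Wewers and Pop.

Let $\Pi_\mu$ be the quotient of $\Pi$ which is an extension of $G$ by the maximal prime-to-$p$ quotient of $\pi_1(V)$. It turns out that this non-abelian object is determined by a character of $G$.

\begin{corollary}\label{cor:character}
Let $V\to C$ and $V'\to C'$ be connected \'etale $G$-covers of affine curves in characteristic $p$, defined by $\mu$ and $\mu'$. Assume that $H^1(V,\bbQ_\ell)\cong H^1(V',\bbQ_\ell)$ as $G$-modules for a prime $\ell\neq p$. Then $\Pi_\mu\cong\Pi_{\mu'}$ over $G$, and $(\mu,\alpha)$ is properly solvable if and only if $(\mu',\alpha)$ is.
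\end{corollary}

We turn to subgroups. A subgroup $N$ \textbf{lies in a diamond} if there are normal subgroups $K_1,K_2$ of the ambient group with $K_1\cap K_2\leq N$, $K_1\not\leq N$ and $K_2\not\leq N$. Haran \cite{Haran} proved that such a subgroup of a free profinite group of infinite rank is free. For curves in characteristic $0$, diamond theorems are due to Bary-Soroker \cite{BS} in the affine case and to Bary-Soroker, Stevenson and Zalesskii \cite{BSSZ} in the projective case.

In characteristic $p$, Kumar \cite{Kum} showed that the commutator subgroup of $\Pi$ is free, and Pacheco, Stevenson and Zalesskii \cite{PSZ} studied normal subgroups (see \cite[\S1]{BSK} for the hypothesis their argument needs). Bary-Soroker and Kumar \cite{BSK} proved a diamond theorem under three restrictions: $k$ is countable, $[NK_i:N]\neq p$, and $N$ lies in every normal subgroup of index $p$ whose cover has large genus. The last restriction excludes all tame towers and all $\ell$-adic towers.

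Call an open subgroup of $\Pi$ \textbf{hyperbolic} if its curve is neither $\bbA^1$ nor $\bbG_m$. The complete statement is as follows.

\begin{theorem}\label{thm:diamond}
Let $N\leq\Pi$ lie in a diamond. Then $N$ is a free profinite group if and only if
\begin{enumerate}
\item[(i)] the set of open subgroups containing $N$ has cardinality $|k|$, and
\item[(ii)] at least one of these subgroups is hyperbolic.
\end{enumerate}
In this case $N$ has rank $|k|$.
\end{theorem}

For countable $k$, condition (i) says that $[\Pi:N]=\infty$. Condition (ii) is automatic unless $C$ is $\bbA^1$ or $\bbG_m$.

\begin{corollary}\label{cor:open}
If a normal subgroup $N$ of $\Pi$ satisfies {\rm(i)} and {\rm(ii)}, then every proper open subgroup of $N$ is free.
\end{corollary}

Finally, we obtain the analog of Melnikov's classification. For a finite simple group $S$, let $r_S(N)$ be the supremum of the $n$ such that $S^n$ is a quotient of $N$.

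\begin{theorem}\label{thm:normal}
Let $k$ be countable, and let $N\lhd\Pi$ satisfy {\rm(i)} and {\rm(ii)}. Then the numbers $r_S(N)$ determine $N$ up to isomorphism, independently of $C$ and $k$. The group $N$ is free of rank $\aleph_0$ if and only if all of them are infinite.
\end{theorem}

Examples are given in Section~\ref{sec:examples}. We do not treat projective curves in characteristic $p$, for which the theorem of Pop and Harbater fails.

\section{Affine curves}
In this section we prove Theorem~\ref{thm:main}. We start with the results that we quote.

\begin{fact}\label{fact:pop}
The group $\Pi$ is projective \cite[Proposition~1]{Serre}. A finite embedding problem for $\Pi$ whose kernel $A$ satisfies $A=p(A)$ is properly solvable \cite[Theorem~B]{Pop95}, \cite{Har03}.
\end{fact}

\begin{fact}[\cite{OW,Pop14}]\label{fact:oort}
Let a finite group $G$ act faithfully, with cyclic point stabilizers, on a smooth connected projective $k$-curve $Y$. Then $Y$, with its action, is the special fiber of a smooth projective curve $\mathcal Y$ with $G$-action over a finite extension $R$ of the Witt ring $W(k)$.
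\end{fact}

\begin{fact}\label{fact:simple}
Let $S$ be a non-abelian finite simple group with $p\nmid|S|$. Then $\Aut(S)$ has a normal subgroup of order prime to $p$ with cyclic quotient.
\end{fact}

This follows from the classification: if $p$ divides $|\Aut(S)|$, then $S$ is of Lie type and the $p$-part comes from field automorphisms \cite[Theorems~2.5.12 and~7.1.2]{GLS}.

\subsection{Counting cocycles}
Let $A$ be a finite group of order prime to $p$, on which $\Pi$ acts through a finite quotient $G$. Let $V\to C$ be the corresponding cover and $Y$ the completion of $V$. In sums and products over $y,i$, the point $y$ runs over $Y\smallsetminus V$ and $i$ over the positive integers, so that $G_{y,i}$ is a $p$-group. Put
\[
\Sw(A)=\prod_{y,i}[A:A^{G_{y,i}}]^{|G_{y,i}|/|G|}.
\]
Let $I_x^u\leq\Pi$ be the upper ramification groups at a point at infinity $x$ of $C$. Herbrand's theorem gives
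\begin{equation}\label{eq:upper}
\log\Sw(A)=\sum_{x}\int_0^\infty\log[A:A^{I_x^u}]\,du .
\end{equation}
So $\Sw(A)$ does not depend on $G$, and it depends only on the actions of the wild inertia groups. The Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
-\chi(V)=|G|(d-1)+\sum_{y,i}(|G_{y,i}|-1),
\end{equation}
and therefore
\begin{equation}\label{eq:euler}
\log\bigl(|A|^{d-1}\Sw(A)\bigr)=\frac1{|G|}\Bigl(-\chi(V)\log|A|+\sum_{y,i}\bigl(\log|A|-|G_{y,i}|\log|A^{G_{y,i}}|\bigr)\Bigr).
\end{equation}

We use two standard properties of an action of a $p$-group $Q$ on $A$. First, every cocycle is a coboundary, so $|Z^1(Q,A)|=[A:A^Q]$. Second, $(A/B)^Q=A^QB/B$ for every $Q$-stable normal subgroup $B$.

We also regard $A$ as a finite \'etale group scheme over $C$. Then $|Z^1(\Pi,A)|/|A|$ is the \textbf{mass} of the category of $A$-torsors on $C$: the number of isomorphism classes, each weighted by the inverse of the order of its automorphism group.

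\begin{proposition}\label{prop:GOS}
For every finite $\Pi$-group $A$ of order prime to $p$,
\[
|Z^1(\Pi,A)|=|A|^d\,\Sw(A).
\]
\end{proposition}

We first treat a special case.

\begin{lemma}\label{lem:cyclic}
Proposition~\ref{prop:GOS} holds if all the groups $G_{y,0}$ are cyclic.
\end{lemma}

\begin{proof}
Take $\mathcal Y$ over $R$ as in Fact~\ref{fact:oort}. Let $\bar K$ be an algebraic closure of the fraction field of $R$, and let $\bar R$ be the integral closure of $R$ in $\bar K$. A point of $\mathcal Y(\bar K)$ with nontrivial stabilizer lies in the residue disc of some $y\in Y\smallsetminus V$.

Fix such a $y$, write $\hat{\mathcal O}_{\mathcal Y,y}=R[[z]]$, and let $1\neq\sigma\in G_{y,0}$. The reduction of $\sigma z-z$ vanishes to order
\[
1+\#\{i\geq1:\sigma\in G_{y,i}\}.
\]
By Weierstrass preparation this is the number of zeros of $\sigma z-z$ in the residue disc. The zeros are simple, because in characteristic $0$ a nontrivial automorphism of finite order acts nontrivially on the tangent line at a fixed point.

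In particular, a generator of $G_{y,0}$ fixes a point $\tilde y$ of the disc. We choose the points $\tilde y$ compatibly with the action of $G$, and enlarge $R$ so that they are sections. Their complement $\mathcal V\subset\mathcal Y$ is a $G$-stable lift of $V$.

Each $\sigma\neq1$ fixes exactly $\#\{i\geq1:\sigma\in G_{y,i}\}$ points $v\neq\tilde y$ of the disc. So the stabilizers $G_v$ of these points lie in the cyclic $p$-group $G_{y,1}$, whose subgroups form a chain. It follows that
\begin{equation}\label{eq:multiset}
\parbox{0.8\textwidth}{every nontrivial subgroup occurs as often among the $G_v$, for $v\neq\tilde y$ in the disc, as among the $G_{y,i}$, for $i\geq1$.}
\end{equation}

By \eqref{eq:RH}, \eqref{eq:multiset} and $\chi(\mathcal V_{\bar K})=\chi(V)$, the affine curve $\mathcal V_{\bar K}/G$ has Euler characteristic $1-d$. Let $v_1,\dots,v_s$ represent the non-free $G$-orbits in $\mathcal V_{\bar K}$. By the Riemann existence theorem, the fundamental group $\Lambda$ of the orbifold $[\mathcal V_{\bar K}/G]$ is the profinite completion of the free product
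\[
F_d*G_{v_1}*\cdots*G_{v_s},
\]
where $F_d$ is free of rank $d$. Using \eqref{eq:multiset} again, we get
\[
|Z^1(\Lambda,A)|=|A|^d\prod_{j=1}^s[A:A^{G_{v_j}}]=|A|^d\prod_{v\in\mathcal V(\bar K)}[A:A^{G_v}]^{|G_v|/|G|}=|A|^d\,\Sw(A).
\]

It remains to compare $\Lambda$ with $\Pi$. Consider torsors under the constant group $A$. Since $p\nmid|A|$, Grothendieck's specialization theorem \cite[Exp.~XIII, \S2]{SGA1} shows that restriction of torsors from $\mathcal V_{\bar R}$ to either of the fibers $V$ and $\mathcal V_{\bar K}$ is an equivalence of categories. Both restrictions commute with $G$, which acts on the curves and on $A$. Hence the categories of $G$-equivariant torsors on the two fibers are equivalent. Their masses are $|Z^1(\Pi,A)|/|A|$ and $|Z^1(\Lambda,A)|/|A|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:GOS}]
We argue by induction on $|A|$, for all affine curves at once.

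First assume that $A$ has a $\Pi$-stable normal subgroup $B\neq1,A$. Since $\Pi$ is projective, the map $Z^1(\Pi,A)\to Z^1(\Pi,A/B)$ is surjective. The fiber containing a cocycle $z$ is in bijection with $Z^1(\Pi,{}_zB)$, where ${}_zB$ is $B$ with the action twisted by $z$. On each wild inertia group $z$ is a coboundary, so ${}_zB$ and $B$ are isomorphic as groups with an action of that inertia group. By \eqref{eq:upper}, $\Sw({}_zB)=\Sw(B)$. Also $\Sw(A)=\Sw(B)\Sw(A/B)$, by the second property of coprime actions. The formula for $A$ now follows by induction.

If there is no such $B$, then either $A$ is an $\bbF_\ell$-vector space, or $A=S^n$ with $S$ non-abelian simple and $\Pi$ permutes the factors transitively.

Let $A$ be an $\bbF_\ell$-vector space. Then $\log_\ell\Sw(A)$ is the sum of the Swan conductors of $A$. Since $C$ is affine, $H^2(C,A)=0$. The Grothendieck--Ogus--Shafarevich formula \cite{Ray65} therefore gives
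\[
\frac{|Z^1(\Pi,A)|}{|A|}=\frac{|H^1(C,A)|}{|H^0(C,A)|}=|A|^{d-1}\Sw(A).
\]

Next let $A=S^n$ with $n>1$, and let $H\leq G$ be the stabilizer of the first factor. Then $A=f_*S$ for the finite \'etale map $f\colon V/H\to C$. Torsors under $f_*S$ on $C$ are the same as torsors under $S$ on $V/H$, so the two masses agree. By induction it suffices to check that the right-hand side of \eqref{eq:euler} is the same for $(G,A)$ and for $(H,S)$.

We have $\log|A|=[G:H]\log|S|$. For $Q\leq G$, the group $A^Q$ is the product of the groups $S^{H\cap\gamma Q\gamma^{-1}}$ over the double cosets $H\gamma Q$. As $|H\gamma Q|=|H||Q|/|H\cap\gamma Q\gamma^{-1}|$, we obtain
\[
|Q|\log|A^Q|=\frac1{|H|}\sum_{\gamma\in G}|H\cap\gamma Q\gamma^{-1}|\,\log\bigl|S^{H\cap\gamma Q\gamma^{-1}}\bigr| .
\]
Take $Q=G_{y,i}$, so that $H\cap\gamma Q\gamma^{-1}=H_{\gamma y,i}$, and sum over $y$ and $i$. This gives the required equality.

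Finally let $A=S$. We may take $G\leq\Aut(S)$. Each $G_{y,0}$ is an extension of a cyclic group of order prime to $p$ by the $p$-group $G_{y,1}$. By Fact~\ref{fact:simple}, $G_{y,1}$ is cyclic and the commutator subgroup of $G_{y,0}$ has order prime to $p$. This commutator subgroup lies in $G_{y,1}$, so it is trivial. Thus $G_{y,0}$ is cyclic, and Lemma~\ref{lem:cyclic} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Assume that $p\nmid|A|$, and let $B\leq\Gamma$ map onto $G$. By projectivity there is a weak solution $\psi\colon\Pi\to B$. Let $\Pi$ act on $A\cap B$ by conjugation through $\psi$. The weak solutions with values in $B$ are the maps $z\psi$ with $z\in Z^1(\Pi,A\cap B)$.

For $u>0$ the group $\psi(I_x^u)$ is a $p$-group, hence an isomorphic lift of $\mu(I_x^u)$. So the integrand in \eqref{eq:upper} for $A\cap B$ is $\log c_B(\mu(I_x^u))$. By Herbrand's theorem for the cover defined by $\mu$, and by Proposition~\ref{prop:GOS}, there are exactly $w(B)$ weak solutions with values in $B$. M\"obius inversion gives (a).

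For (b), a proper solution for $\Gamma$ induces one for $\Gamma/p(A)$. Conversely, a proper solution for $\Gamma/p(A)$ lifts to one for $\Gamma$ by Fact~\ref{fact:pop}.
\qed

\medskip
The following crude consequence is all that we need about embedding problems in the sequel, apart from Fact~\ref{fact:pop}.

\begin{lemma}\label{lem:large}
If $d\geq|\Gamma|$, then $(\mu,\alpha)$ is properly solvable.
\end{lemma}

\begin{proof}
We may assume that $p\nmid|A|$. Let $B<\Gamma$ be a proper subgroup that maps onto $G$. Using the same lift $\tilde Q\leq B$ for both indices, we see that $c_B(Q)\leq c_\Gamma(Q)$. Hence $w(B)\leq[\Gamma:B]^{-d}w(\Gamma)\leq2^{-d}w(\Gamma)$. There are fewer than $2^{|\Gamma|}$ such subgroups, so some weak solution takes its values in none of them.
\end{proof}

\section{Diamonds}
In this section we prove Theorem~\ref{thm:diamond}. The wreath product argument is Haran's \cite{Haran}, and the division into cases for countable rank follows \cite{BS,BSSZ}. Until Section~\ref{sec:proof}, $\Pi$ denotes an arbitrary profinite group.

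An \textbf{overgroup} of a subgroup $N$ is an open subgroup containing $N$. A finite embedding problem for $N$ extends to some overgroup. We fix such an extension when needed, and restrict it to the smaller overgroups. An embedding problem is \textbf{minimal} if its kernel is a minimal normal subgroup of $\Gamma$.

\subsection{Induced embedding problems}
Let $E_0$ be an open subgroup of a profinite group $E$, and let $\calE=(\mu\colon E_0\to G,\ \alpha\colon\Gamma\to G)$ have kernel $A$. Let $\Omega$ be the set of right cosets of $E_0$, with base point $o=E_0$. A set of coset representatives containing $1$ gives a homomorphism $\tilde\mu\colon E\to G\wr\Sym(\Omega)$, whose $o$-coordinate on $E_0$ is $\mu$. Let $\tilde G$ be its image, and let $\tilde\Gamma$ be the preimage of $\tilde G$ in $\Gamma\wr\Sym(\Omega)$. The \textbf{induced problem} is $(\tilde\mu\colon E\to\tilde G,\ \tilde\Gamma\to\tilde G)$. Its kernel is $A^\Omega$, and $|\tilde\Gamma|$ is bounded in terms of $|\Gamma|$ and $|\Omega|$.

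\begin{lemma}\label{lem:wreath}
Let $\calE$ be minimal, and let $K_1,K_2\lhd E$ satisfy $[K_1:K_1\cap E_0]\geq3$ and $[K_2:K_2\cap E_0]\geq2$. If the induced problem is properly solvable, then $\calE$ has a proper solution $\psi$ with $A\leq\psi(K_1\cap K_2\cap E_0)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a proper solution of the induced problem. The $o$-coordinate $\psi$ of $\Psi|_{E_0}$ is a proper solution of $\calE$.

Choose $h_2\in K_2$ with $oh_2\neq o$, and $h_1\in K_1$ with $oh_1\notin\{o,oh_2\}$. Choose $e\in E$ such that $\Psi(e)$ lies in $A^\Omega$ and has support $\{o\}$. Then $\Psi([e,h_1])$ has support $\{o,oh_1\}$. So the element $[[e,h_1],h_2]\in K_1\cap K_2$ maps to an element of $A^\Omega$ with a nontrivial coordinate at $oh_2$. A conjugate of it in $E$ has a nontrivial coordinate at $o$. Thus $A\cap\psi(K_1\cap K_2\cap E_0)$ is a nontrivial normal subgroup of $\Gamma$, and it equals $A$ by minimality.
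\end{proof}

\subsection{Asymptotically free groups}

\begin{definition}
A profinite group $\Pi$ is \textbf{asymptotically free} if, for every $n$, all finite embedding problems with $|\Gamma|\leq n$ are properly solvable for all open subgroups of sufficiently large index.
\end{definition}

The property passes to open subgroups, and free profinite groups of infinite rank have it. By the Riemann--Hurwitz formula, a cover of degree $n$ of an affine curve multiplies $d-1$ by at least $n$. So by Lemma~\ref{lem:large}, \emph{hyperbolic open subgroups of $\pi_1(C)$ are asymptotically free}.

A \textbf{bounded family over $N$} is a sequence of pairs $E_0\leq E$ of overgroups of $N$ such that $[E:E_0]$ is bounded and $[\Pi:E]\to\infty$. For a subgroup $K$ we put
\[
\lambda(K)=[K\cap E:K\cap E_0],
\]
the length of the orbit of the trivial coset under $K\cap E$. An inequality for $\lambda(K)$ is understood to hold for every pair in the family. Intersecting each $E_0$ with a fixed overgroup of $N$ keeps the family bounded and does not decrease $\lambda$. Moreover,
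\begin{equation}\label{eq:length}
K\lhd\Pi\ \text{ and }\ F\leq NK\quad\Longrightarrow\quad\lambda(K)\geq\lambda(F),
\end{equation}
because $F\cap E\leq N(K\cap E)$ and $N\leq E_0$.

\begin{lemma}\label{lem:families}
Let $N\leq F\leq\Pi$. In each of the following cases there is a bounded family over $N$ with $\lambda(F)\geq3$.
\begin{enumerate}
\item[(a)] $\Pi$ is asymptotically free, $F$ is open, $[\Pi:N]=\infty$, and some finite embedding problem for $N$ has no proper solution.
\item[(b)] $N$ is contained in uncountably many open subgroups of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend the problem to an overgroup $H\leq F$. Every overgroup $E\leq H$ of large index has a proper solution $\psi$. It is not surjective on $N$, so $N\ker\psi$ is a proper subgroup of $E$ of index at most $|\Gamma|$. Doing this twice gives an overgroup $E_0\leq E$ with $4\leq[E:E_0]\leq|\Gamma|^2$.

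(b) Every open subgroup of $F$ is the intersection of $F$ with an open subgroup of $\Pi$. So there are overgroups $H_1,H_2,\dots$ of $N$, all of the same index, such that the groups $F\cap H_j$ are distinct. After passing to a subsequence, the groups $F\cap H_1\cap\dots\cap H_j$ decrease strictly. Take $E=H_1\cap\dots\cap H_j$ and $E_0=E\cap H_{j+1}\cap H_{j+2}$.
\end{proof}

Let $m$ be an infinite cardinal, let $\Pi$ have at most $m$ open subgroups, and let $N$ have $m$ overgroups. Suppose that $N$ is not free of rank $m$. By the theorems of Iwasawa and Chatzidakis \cite[\S24.8 and Theorem~25.1.7]{FJ}, some nontrivial finite embedding problem $\calE$ for $N$ has no proper solution if $m=\aleph_0$, and has fewer than $m$ proper solutions if $m>\aleph_0$. Refining along a chief series, we may take $\calE$ to be minimal. There is then an intersection $N^*$ of fewer than $m$ open normal subgroups of $\Pi$ such that
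\begin{equation}\label{eq:witness}
\text{every proper solution of $\calE$ is trivial on $N\cap N^*$.}
\end{equation}
We call $(\calE,N^*)$ a \textbf{witness}. We are free to intersect $N^*$ with an open normal subgroup.

By compactness, a subgroup containing an intersection of fewer than $m$ open subgroups has fewer than $m$ overgroups. In particular $[N^*:N^*\cap N]=\infty$.

\begin{proposition}\label{prop:abstract}
Let $\Pi$ be asymptotically free with at most $m$ open subgroups, where $m$ is infinite. If $N$ lies in a diamond and has $m$ overgroups, then $N$ is free of rank $m$.
\end{proposition}

\begin{proof}
Assume not, and take a witness $(\calE,N^*)$ and a diamond $(K_1,K_2)$. We may assume that
\[
K_1\leq N^*\quad\text{and}\quad[K_1:K_1\cap N]=\infty .
\]
Indeed, if $K_1\cap N^*\cap N$ has infinite index in $K_1\cap N^*$, replace $K_1$ by $K_1\cap N^*$. Otherwise $K_1\cap N^*\cap U\leq N$ for an open normal subgroup $U$, and we use the diamond $(N^*\cap U,K_1)$.

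No bounded family over $N$ has one of $\lambda(K_1),\lambda(K_2)$ at least $3$ and the other at least $2$. For otherwise we could shrink the $E_0$ so that $\calE$ extends to them. The induced problem for $E$ would be properly solvable once $[\Pi:E]$ is large. Lemma~\ref{lem:wreath}, applied to $K_1\cap E$ and $K_2\cap E$, would give a solution whose image on $K_1\cap K_2\leq N\cap N^*$ contains $A$. This contradicts \eqref{eq:witness}.

Fix an overgroup $H$ of $N$ with $[K_1:K_1\cap H]\geq3$ and $K_2\not\leq H$. If $NK_1K_2$ had infinite index, then its overgroups $E$ and the groups $E_0=E\cap H$ would give a family of the excluded kind. So we may replace $\Pi$ by the open subgroup $NK_1K_2$. Put $F_i=NK_i$ and $F=F_1\cap F_2$. Then:
\begin{enumerate}
\item[(1)] No bounded family over $F_i$ has $[E:E_0]\geq3$.
\item[(2)] No bounded family over $N$ has $\lambda(F)\geq3$.
\end{enumerate}
For (1), let $\{i,j\}=\{1,2\}$. Since $F_iK_j=\Pi$, such a family has $\lambda(K_j)=[E:E_0]\geq3$. After intersecting $E_0$ with $H$ we also have $\lambda(K_i)\geq2$, which is excluded. Statement (2) follows from \eqref{eq:length}.

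Assume that $m>\aleph_0$. By (1), (2) and Lemma~\ref{lem:families}(b), each $F_i$ has countably many overgroups, and $N$ lies in countably many open subgroups of $F$. So $N$ is an intersection of countably many open subgroups of $\Pi$, a contradiction.

Assume that $m=\aleph_0$. By (2) and Lemma~\ref{lem:families}(a), $F$ is not open. So some $F_i$ has infinite index. By (1), Lemma~\ref{lem:families}(a) and Iwasawa's theorem, $F_i$ is free of rank $\aleph_0$. Open subgroups of $F_i$ are free of rank $\aleph_0$, and so are subgroups lying in a diamond of $F_i$ \cite[Theorem~25.4.3]{FJ}. Hence $[F_i:N]=\infty$, and $K_j\cap F_i\leq N$ for $j\neq i$.

Lemma~\ref{lem:families}(a), applied inside $F_i$, gives a bounded family $(E,E_0)$ over $N$ with $[E:E_0]\geq3$. Since $\Pi/K_j\cong F_i/(F_i\cap K_j)$, the pairs $(EK_j,E_0K_j)$ form a bounded family over $F_j$ in $\Pi$ with the same indices. This contradicts (1).
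\end{proof}

\subsection{Proof of Theorem~\ref{thm:diamond}}\label{sec:proof}
We return to $\Pi=\pi_1(C)$ and put $m=|k|$. The group $\Pi$ has $m$ open subgroups, and $\dim H^1(\Pi,\bbF_p)=m$.

\emph{The conditions are necessary.} Let $\ell\neq p$ be a prime. If $N$ is free, then $H^1(N,\bbF_\ell)$ and $H^1(N,\bbF_p)$ have the same dimension. The first space is the direct limit of the finite spaces $H^1(H,\bbF_\ell)$ over the overgroups $H$. A nonzero class in $H^1(\Pi,\bbF_p)$ vanishes on $N$ only if its kernel is an overgroup.

If (i) fails, it follows that the two dimensions are $<m$ and $m$. If (ii) fails, then the first is at most $1$, and $C$ is $\bbA^1$ or $\bbG_m$ with coordinate $t$. Take distinct $a,b\geq3$ prime to $p$. Every nontrivial combination of the Artin--Schreier classes of $t^a$ and $t^b$ gives a cover of positive genus. So the second dimension is at least $2$.

\emph{The conditions are sufficient.} If $N$ lies in a diamond of some hyperbolic overgroup, then Proposition~\ref{prop:abstract} applies. This settles the theorem unless $C$ is $\bbA^1$ or $\bbG_m$.

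Assume that there is no such overgroup, and let $H$ be any hyperbolic overgroup. One of $K_1,K_2$, call it $K$, satisfies $K\cap H\leq N$. Let $U$ be the normal core of $H$. No overgroup $E$ of $NK$ is hyperbolic, since $(U\cap E,K)$ is a diamond for $N$ in $E$.

Suppose that $N$ is not free of rank $m$, and take a witness $(\calE,N^*)$ with $N^*\leq U$. The kernel $A$ of $\calE$ is a power of a simple group, so either $A=p(A)$ or $p\nmid|A|$.

If $A=p(A)$, apply Lemma~\ref{lem:wreath} to $E=\Pi$, the normal subgroups $N^*$ and $K$, and a small overgroup $E_0$ of $N$. The induced problem is properly solvable by Fact~\ref{fact:pop}. As $N^*\cap K\leq N$, this contradicts \eqref{eq:witness}.

So $p\nmid|A|$. Shrink $H$ so that $\calE=(\mu,\alpha)$ extends to it, and so that the overgroups of $NK$ in $HK$ either all correspond to $\bbA^1$ or all correspond to $\bbG_m$. Then shrink $N^*$ so that it lies in $\ker\mu\leq H$.

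The map $E\mapsto EK$ is an index-preserving bijection from the overgroups of $N$ in $H$ to the overgroups of $NK$ in $HK$. A finite \'etale map $\bbG_m\to\bbG_m$ is a Kummer cover. A finite \'etale map $\bbA^1\to\bbA^1$ of degree greater than $1$ has degree divisible by $p$. Hence:
\begin{enumerate}
\item[(1)] An overgroup $E\leq H$ of $N$ contains at most one overgroup of $N$ of any given index prime to $p$.
\item[(2)] If $m>\aleph_0$ and $N\leq D_0\leq D\leq H$, with $[D:D_0]$ finite and prime to $p$, then $D_0=D$.
\end{enumerate}
For (2), note that a tower of Kummer covers is countable, so all the curves are $\bbA^1$. Multiplying $D_0$ and $D$ by a small open normal subgroup of $H$ reduces to the case where both are open.

Assume that $m=\aleph_0$, and put $n=|A|$. Since $H$ is asymptotically free, some overgroup $E\leq H$ has a proper solution $(\psi_1,\dots,\psi_n)$ for the $n$-fold fiber power of $\Gamma$ over $G$. No $\psi_i$ is surjective on $N$, so the index of $N\ker\psi_i$ in $E$ is a divisor of $|A|$ other than $1$. These $n$ subgroups are distinct, because $N\ker\psi_i\ker\psi_j=N(E\cap\ker\mu)=E$ for $i\neq j$. Two of them have the same index, contrary to (1).

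Assume that $m>\aleph_0$. Then $N$ lies in uncountably many open subgroups of $NN^*$, since otherwise it would be an intersection of fewer than $m$ open subgroups of $\Pi$. By Lemma~\ref{lem:families}(b) and \eqref{eq:length}, there is a bounded family over $N$ in $H$ with $\lambda(N^*)\geq3$. For a pair of large index, Lemma~\ref{lem:wreath} with both normal subgroups equal to $N^*\cap E$ gives a solution $\psi$ on $E_0$ with $\psi(N^*\cap E_0)=A$. Now
\[
[N(N^*\cap E_0):N(N^*\cap\ker\psi)]=[A:\psi(N\cap N^*)],
\]
and by (2) this index is $1$. So $\psi|_N$ is a proper solution which contradicts \eqref{eq:witness}.
\qed

\section{Applications}
\subsection{Proof of Corollary~\ref{cor:character}}
Let $\alpha\colon\Gamma\to G$ have kernel $A$ of order prime to $p$. We use Wielandt's fixed point formula \cite{Wie} in the following form. There is a real function $f$ on the $p$-elements of $G$, depending only on $\alpha$, such that
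\begin{equation}\label{eq:wielandt}
|Q|\log|C_A(\tilde Q)|=\sum_{\sigma\in Q}f(\sigma)\qquad\text{for every $p$-subgroup $Q\leq G$.}
\end{equation}

To see this, define $f(\sigma)$, as a function of $\langle\sigma\rangle$, by imposing \eqref{eq:wielandt} for cyclic $Q$. For general $Q$, choose a $\tilde Q$-stable Sylow $q$-subgroup of $A$ for each prime $q$. Let $\beta_q$ be the sum of the Brauer characters of the factors in a $\tilde Q$-stable elementary abelian series of it. By coprime action, the function $\sum_q\beta_q\log q$ satisfies \eqref{eq:wielandt} for all subgroups of $Q$. Its average over the generators of each cyclic subgroup is therefore $f$, which proves \eqref{eq:wielandt} for $Q$.

Put $t(\sigma)=1-\operatorname{tr}(\sigma\mid H^1(V,\bbQ_\ell))$. Then $t(1)=\chi(V)$. For $\sigma\neq1$, the Lefschetz formula shows that $t(\sigma)$ is the number of pairs $(y,i)$ with $i\geq1$ and $\sigma\in G_{y,i}$. Substituting \eqref{eq:wielandt} in \eqref{eq:euler}, we find
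\[
\log\frac{w(\Gamma)}{|A|}=-\frac1{|G|}\sum_{\sigma}f(\sigma)\,t(\sigma),
\]
where $\sigma$ runs over the $p$-elements of $G$. So $w(\Gamma)$ is the same for $\mu$ and $\mu'$, and likewise every $w(B)$. The last assertion of the corollary now follows from Theorem~\ref{thm:main}.

In particular, the finitely generated groups $\Pi_\mu$ and $\Pi_{\mu'}$ have the same finite quotients over $G$. By compactness each maps onto the other over $G$. These maps are isomorphisms, since finitely generated profinite groups are Hopfian.
\qed

\subsection{Proof of Corollary~\ref{cor:open}}
Let $M$ be a proper open subgroup of $N$, and choose an open normal subgroup $U$ of $\Pi$ with $U\cap N\leq M$. Since $[\Pi:M]=\infty$, the pair $(U,N)$ is a diamond for $M$. Conditions (i) and (ii) pass from $N$ to $M$, so Theorem~\ref{thm:diamond} applies.
\qed

\subsection{Proof of Theorem~\ref{thm:normal}}
We follow Melnikov's argument \cite[Chapter~8]{RZ}. For a profinite group $N$, let $M(N)$ be the intersection of its maximal open normal subgroups. Then $N/M(N)$ is a product of finite simple groups, and for countably based $N$ it is determined by the numbers $r_S(N)$. An epimorphism $N\to G$ maps $M(N)$ onto $M(G)$. Consider the property
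\begin{enumerate}
\item[(L)] every finite embedding problem for $N$ with $\ker\alpha\leq M(\Gamma)$ is properly solvable.
\end{enumerate}

A normal subgroup $N$ of infinite index in an asymptotically free group has (L). Indeed, extend the problem to an overgroup of large index and take a proper solution $\psi$ there. Then $\psi(N)$ is normal in $\Gamma$ and $\psi(N)M(\Gamma)=\Gamma$, so $\psi(N)=\Gamma$. Thus the groups in the theorem have (L), and so does the free profinite group $\hat F_\omega$ of rank $\aleph_0$.

It remains to show that two countably based groups $N,N'$ with (L) are isomorphic once there is an isomorphism $\theta\colon N/M(N)\to N'/M(N')$. Call epimorphisms $\mu\colon N\to G$ and $\mu'\colon N'\to G$ onto a finite group \emph{matched} if the induced maps to $G/M(G)$ correspond under $\theta$.

Let $(\mu,\mu')$ be matched, and let $\psi\colon N\to\Gamma$ be a finite quotient through which $\mu$ factors. Put
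\[
\Gamma_1=G\times_{G/M(G)}\Gamma/M(\Gamma).
\]
The map $\Gamma\to\Gamma_1$ is onto, and its kernel lies in $M(\Gamma)$. The maps $\mu'$, $\theta$ and $\psi$ define a homomorphism $N'\to\Gamma_1$. It is onto, because it is onto $\Gamma/M(\Gamma)$ and sends $M(N')$ onto $M(G)\times1$. By (L) it lifts to an epimorphism $\psi'\colon N'\to\Gamma$, which lifts $\mu'$ and is matched with $\psi$. Alternating the roles of $N$ and $N'$ and passing to the limit, we get $N\cong N'$.
\qed

\subsection{Some examples}\label{sec:examples}
We first evaluate Theorem~\ref{thm:main} in three cases.

\begin{examples}
\begin{enumerate}
\item Let $\mu$ be tame. Then $G$ is generated by $d$ elements and $w(B)=|A\cap B|^d$. By Gasch\"utz's lemma, the problem is properly solvable if and only if $\Gamma/p(A)$ is generated by $d$ elements. The case $G=1$ is Abhyankar's conjecture, which enters the proof through Fact~\ref{fact:pop}.
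\item Let $\mu$ be the cover $z^p-z=h(t)$ of $\bbA^1$, where $\deg h=j$ is prime to $p$. Let $\Gamma=A\rtimes\langle\sigma\rangle$ with $p\nmid|A|$. Then $w(B)=c_B(G)^j$ counts the $j$-tuples of $A$-conjugates of $\sigma$ in $B$. So the problem is properly solvable if and only if $\Gamma$ is generated by $j$ conjugates of $\sigma$.
\item Let $q$ be a power of $p$, and let $V$ be the affine Hermitian curve $z^q+z=t^{q+1}$. It is an \'etale cover of $\bbA^1$ whose group $G$ has order $q^3$ and center $Z$ of order $q$. For large $q$ this cover violates the Hurwitz bound, so it does not lift to characteristic $0$. At infinity $G_1=G$ and $G_2=\dots=G_{q+1}=Z$. Hence for $\Gamma=A\rtimes G$ with $p\nmid|A|$, the number of weak solutions is
\[
[A:C_A(G)]\cdot[A:C_A(Z)]^{1/q}.
\]
\end{enumerate}
\end{examples}

In the remaining examples $k$ is countable and $C$ is neither $\bbA^1$ nor $\bbG_m$.

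\begin{examples}
\begin{enumerate}
\item The kernel $N$ of a representation $\Pi\to\operatorname{GL}_n(\bbZ_\ell)$ with infinite image is free, for every prime $\ell$ including $p$. Indeed, all open subgroups of $\Pi/N$ are generated by a fixed number $b$ of elements. For any $s$, an overgroup of large index maps onto $S^s$, and then $N$ maps onto $S^{s'}$ with $s'\geq s-|S|^b$. Now apply Theorem~\ref{thm:normal}.
\item Let $N$ be the kernel of the map from $\Pi$ to the tame fundamental group. It is generated by pro-$p$ groups, so $r_S(N)=0$ if $p\nmid|S|$. If $p$ divides $|S|$, then $\Pi$ maps onto every $S^s$ while $\Pi/N$ is finitely generated, so $r_S(N)=\infty$. The normal subgroup of $\hat F_\omega$ generated by its Sylow $p$-subgroups has the same invariants and has property (L). So $N$ is isomorphic to it, whatever the curve $C$.
\item Let $C$ be the modular curve $Y(n)$ over $\bar{\bbF}_p$, with $n\geq3$ prime to $p$. The image of $\Pi$ in $\prod_{\ell\neq p}\operatorname{SL}_2(\bbZ_\ell)$ is the principal congruence subgroup of level $n$, which is a direct product of two infinite groups. By Theorem~\ref{thm:diamond}, the congruence kernel is a free profinite group of rank $\aleph_0$.
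\end{enumerate}
\end{examples}

Condition (ii) is not a consequence of the other hypotheses of Theorem~\ref{thm:diamond}. The kernel of $\pi_1(\bbG_m)\to\prod_{\ell\neq p}\bbZ_\ell$ has infinite index and lies in a diamond, but it is not free.

\end{document}
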